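\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Sb{\overline{S}}
\newcommand{\claim}[1]{\medskip\noindent #1:\ }

\begin{document}

\title{Multi-Point Formulas for the Pontrjagin Dual of Spin Bordism in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\newpage

\section{Introduction}

\subsection{Preview}

Let $\alpha$ be an element of the Pontrjagin dual of the $n$-dimensional Spin bordism of a space $X$. Can $\alpha(M)$ be read off from a triangulation of $M$ by a finite formula? If so, how many places in $M$ must the formula look at simultaneously? This paper answers both questions, for every $n$, every $X$ and every $\alpha$.\\

In dimensions 3 and 4, Brumfiel and Morgan [4], [5] represent $\alpha$ by a triple of cochains $(w,p,a)$ on $X$. To evaluate a triple on $M$ they subdivide $M$, map it to auxiliary spaces, and take Spin bordism classes and Arf invariants of transverse inverse images. They point out that their cochain calculations are impractical above dimension 4.\\

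We look for formulas of the following kind. Order the vertices of $M$ in any way. Record the Spin structure by cochains and the map to $X$ by a simplicial map. The {\em pattern} of a set $S$ of vertices is the isomorphism type of a simplicial neighborhood of $S$ of some fixed radius, with this data and with the induced order of its vertices. A {\em $k$-point formula} for $\alpha$ is an $\R/\Z$-valued function $\phi$ of patterns such that, for every $M$ and every vertex order,
\begin{equation}\label{formula}
\alpha(M)\ =\ \sum_{1\le |S|\le k}\phi(\text{pattern of }S).
\end{equation}
No subdivision, transversality or bounding manifold is needed to evaluate the right side. We call the least possible $k\geq 1$ the {\em arity} of $\alpha$.\\

These definitions make sense for any tangential structure $B\to BPL$, and are made precise in \S1.5. Write $F^s_\ell\Omega_n^B$, for $s\ge1$, for the $\ell$-primary part of the $s^{th}$ stage of the Adams filtration of $\Omega^B_n$ based on integral homology.

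\claim{THEOREM} {\em Let $n,k\ge 1$. A character $\alpha\colon\Omega_n^B\to\R/\Z$ has a $k$-point formula if and only if
\begin{equation}\label{cond}
\alpha(F^s_\ell\Omega^B_n)=0\quad\text{for every prime power }\ell^s>k.
\end{equation}
In that case it has one of radius $2$. In particular every character has a formula. Its arity is the largest prime power $\ell^s$ with $\alpha(F^s_\ell\Omega_n^B)\neq0$, or $1$ if there is none, and is at most $2^n$.}\\

So the bordism class of a triangulated manifold is determined by counting patterns, and the Adams filtration measures exactly how large the patterns must be. For Spin bordism we obtain the following in \S7.

\begin{enumerate}
\item The arity is at most $2^{\varphi(n)}$, where $\varphi(n)$ is the number of integers $0<i\le n$ congruent to $0,1,2$ or $4$ mod 8. For smooth Spin bordism of $B\Z/2$ this bound is attained whenever $n\equiv 3$ mod 4. Eight points suffice through dimension 7, and seven do not.
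\item In dimension 4 the three layers $w$, $p$ and $a$ of [5] correspond exactly to the arities 1, 2 and 4.
\item The generator of the dual of $\widetilde\Omega_5^{spin}(B\Z/3)=\Z/9$ has arity 3. In dimension $4t+1$ the group $\Z/3$ has an invariant of arity $3^t$. Summing over auxiliary finite gauge fields cannot lower this number.
\end{enumerate}

\subsection{Comments on Physics and on Earlier Work}

For a finite group $\Gamma$, characters of the Spin bordism of $B\Gamma$ are the proposed partition functions of fermionic phases protected by $\Gamma$, see [14]. Physicists want to compute them from a triangulation of space-time. A group cocycle gives a 1-point formula. The Grassmann integral of Gu and Wen [13], [11] gives a 2-point formula, since the sign produced by rearranging odd variables is a count of inversions. Further layers have been added one at a time, see [5], [24]. The $\Z/9$ invariant above already lies beyond the three layers of supercohomology, see [8]. Formula (\ref{formula}) treats all layers at once.\\

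One-point formulas are classical. Levitt and Rourke [16] proved that characteristic classes have them, and Gaifullin [10] found an explicit one for the first Pontrjagin class. Del Zotto, Gadde and Putrov [9] recently determined the bordism invariants that have local formulas in a narrower sense than ours. For $k>1$ our formulas are analogues of the Gauss diagram formulas for Vassiliev invariants [12].\\

The closest earlier work in homotopy theory is due to Podkorytov [18]. He studied invariants of maps from a fixed complex that are determined linearly by the values of the map at $k$ points, and characterized them, in the stable range, by the lower central series of a simplicial group. Our lower bound rests on his theorem, which we state in \S6.1. Our CLAIM 2 is a counterpart, for the Adams filtration, of the other half of his theorem. That Adams filtration $s$ goes with polynomial degree $\ell^s$ is also a theme of [2] and of Kuhn [15]. The use of the dual cells of a large simplex in \S4.1 is borrowed from Ranicki [20, \S12].\\

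Two limits of the result should be stated. The function $\phi$ is produced by a construction involving choices, and we do not tabulate it. Also, a $k$-point formula with $k>1$ is not a product of local Boltzmann weights. We do not decide which invariants are values of arbitrary finite tensor networks.

\subsection{Plan of the Paper}

In \S\S1.4--1.5 we fix definitions. In \S2 we recall two low dimensional cases. The proof of the theorem is assembled in \S3 from four claims. Two of these are local forms of the Pontrjagin-Thom construction, proved in \S4. The claim that produces formulas is proved in \S5, using the Magnus expansion of a free group. The claim that rules out shorter formulas is proved in \S6. The applications to Spin bordism are in \S7. The appendices in \S8 compare two Adams filtrations and discuss framed manifolds.

\subsection{Terminology, Conventions, and Notations}

A character is a homomorphism to $\R/\Z$. Characters always extend from subgroups. The letter $\ell$ denotes a prime.\\

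Let $\Sb$ be the fiber of the map $S\to H\Z$ from the sphere spectrum. For a spectrum $E$ set
$$F^s\pi_nE=Image\big(\pi_n(\Sb^{\wedge s}\wedge E)\to\pi_nE\big).$$
Then $F^1$ is the kernel of the Hurewicz map, which is a torsion group, and $F^s_\ell$ is the $\ell$-primary part of $F^s$. Replacing $H\Z$ by $H\F_\ell$ gives the usual mod $\ell$ Adams filtration, which we write $A^s_\ell$. We use the following standard facts, see [21, Ch.~2].

\begin{enumerate}
\item[(i)] Both filtrations are natural. We have $F^s\subset A_\ell^s$ and $\ell A^s_\ell\subset A^{s+1}_\ell$.
\item[(ii)] Call $E\to E'$ {\em homologically null} if its composite into $H\Z\wedge E'$ is null. Such a map carries $F^s$ into $F^{s+1}$.
\item[(iii)] If the cofibers in a tower $E=E_0\leftarrow\cdots\leftarrow E_s$ are $H\Z$-modules, then every element of $F^s$ lifts to $E_s$. The same holds for $H\F_\ell$-modules and $A^s_\ell$.
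\end{enumerate}

For a pointed simplicial set $W$, let $GW$ be Milnor's free simplicial group on $W$, with the base point as identity. It is a model for $\Omega\Sigma W$, so there are maps $\pi_mW\to\pi_mGW\to\pi^{st}_mW$ to the stable homotopy group. The lower central series of a group is written $\gamma_1\supset\gamma_2\supset\cdots$.

\subsection{Simplicial Models for Manifolds with Structure}

An {\em ordered manifold} is a closed combinatorial $n$-manifold with a total order on its vertices. Write $D(\sigma)$ for the dual cell of a simplex $\sigma$. The tangent microbundle over $D(\sigma)$ depends only on the star of $\sigma$. Working up through the dual cells, one can therefore choose bundle maps to the universal bundle, for all ordered manifolds, so that the choice over $D(\sigma)$ depends only on the ordered star of $\sigma$. This is the method of [16]. We fix such choices and compose with the inversion map of $BPL$. We obtain normal Gauss maps $\nu_M\colon M\to BPL$. The restriction of $\nu_M$ to a simplex depends only on the ordered union of the stars of its vertices.\\

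Let $B\to {\rm Sing}\,BPL$ be a Kan fibration. A {\em marking} of an ordered manifold is a simplicial lift of $\nu_M$ to $B$. Every $B$-structure is represented by a marking, and a marked manifold has a class $[M]\in\Omega_n^B=\pi_nMB$. We write $T_q$ for the $q^{th}$ Thom space of $MB$, so that $\Omega_n^B=\pi_{n+q}T_q$ for large $q$.\\

The main example is PL Spin bordism of a Kan complex $X$. Fix cocycles $w_1,w_2$ on $BPL$ representing the Stiefel-Whitney classes. A marking is then a simplicial map $M\to X$ together with $\Z/2$ cochains $o,\eta$ satisfying
$$do=\nu_M^*w_1,\qquad d\eta=\nu_M^*w_2.$$
For smooth Spin bordism one takes $B\simeq BSpin\times X$, and the marking also records a smoothing. Since $PL/O$ is 6-connected and $\Omega_7^{spin}(pt)=0$, the two theories and their filtrations agree for $n\le7$.\\

The 1-star of a vertex is its closed star. Its $(r+1)$-star is the union of the closed stars of the vertices of its $r$-star. The {\em pattern of radius $r$} of a set $S$ of vertices is the union of their $r$-stars, with the restricted marking and the distinguished subset $S$, up to order preserving isomorphism. The order is retained between all the vertices of a pattern, including those in different components.

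\section{Review of Two Low Dimensional Cases}

\subsection{Dimension 1}

Computing the invariant $\Omega_1^{spin}(pt)\to\Z/2$ amounts, up to local terms, to counting components mod 2. Let $M$ be an oriented ordered 1-manifold with $N$ vertices, and let $v^+$ be the vertex following $v$ along $M$. Calculating the sign of the permutation $v\mapsto v^+$ in two ways gives
$$\#\pi_0M\ \equiv\ N+\#\{u<v\ |\ u^+>v^+\}\pmod 2.$$
This is a 2-point formula. There is no 1-point formula, because the two double covers of a long circle can be ordered so that they contain the same 1-point patterns equally often. This agrees with the theorem, since the non-bounding circle has Adams filtration 1.

\subsection{Dimension 4}

Let $X$ be connected. By [5], a character of $\widetilde\Omega_4^{spin}(X)$ is represented by a triple
$$(w,p,a)\in C^4(X;\R/\Z)\times C^3(X;\Z/2)\times Z^2(X;\Z/2)$$
with $dp=a^2$ and $dw$ a certain function of $p$ and $a$. By [5, \S7.5], the character has a representative $(w,p,0)$ exactly when it vanishes on the image of the reduced bordism of the 2-skeleton. It has a representative $(w,0,0)$ exactly when it vanishes on the image of the reduced bordism of the 3-skeleton. We return to this case in \S7.2.

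\section{Preview of the Proof of the Theorem}

\subsection{The Four Claims}

A {\em labelling} of an ordered manifold is an increasing map from its vertices to the non-negative integers. For a labelled marked manifold $M$ and an integer $v$, let $P_v(M)$ be the labelled marked 2-star of the vertex with label $v$. Put $P_v(M)=\emptyset$ if there is no such vertex.

\claim{CLAIM 1} {\em Suppose given finitely many labelled marked $n$-manifolds $M$. For large $m$ there are a triangulation $L$ of $S^m$, with top simplices $0^*,\dots,(m+1)^*$, and pointed maps $a_M\colon S^m\to T_{m-n}$ representing $[M]$, such that $a_M|v^*$ depends only on $P_v(M)$.}\\

Let $L$ be a pointed ordered triangulation of $S^m$. Call a function of pointed simplicial maps $a\colon L\to W$ {\em $k$-local} if it is a finite sum of functions, each depending only on the restriction of $a$ to some $k$ top simplices.

\claim{CLAIM 2} {\em Let $W$ be a finite pointed simplicial set of dimension at most $m$. Let $\chi$ be a character of $\pi^{st}_mW$ that vanishes on $F^s_\ell$ whenever $\ell^s>k$. Then $a\mapsto\chi[a]$ is $k$-local.}\\

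Say that a formal integer combination $\sum c_ia_i$ of maps {\em cancels on $U$} if $\sum c_i\,(a_i|U)=0$ in the free abelian group generated by the maps defined on $U$.

\claim{CLAIM 3} {\em Let $x\in F^s_\ell\Omega_n^B$ with $\ell^s>k$. For large $m$ there are finitely many maps $a_i\colon S^m\to T_{m-n}$, integers $c_i$, and $\epsilon>0$, such that $\sum c_i[a_i]=x$ and $\sum c_ia_i$ cancels on every union of $k$ balls of radius $\epsilon$.}

\claim{CLAIM 4} {\em Given $a_i,c_i$ as in CLAIM 3 and any $r$, there are marked manifolds $M_i$ with $[M_i]=[a_i]$ such that, for every pattern $P$ of radius $r$ with at most $k$ distinguished vertices,
$$\sum_i c_i\cdot\#\{S\subset M_i\ |\ \text{the pattern of $S$ is $P$}\}=0.$$}

\subsection{The Condition Is Necessary}

Suppose $\alpha$ has a $k$-point formula of some radius $r$, and let $x\in F^s_\ell\Omega_n^B$ with $\ell^s>k$. Apply (\ref{formula}) to the manifolds given by CLAIMS 3 and 4. We get $\alpha(x)=\sum c_i\alpha(M_i)=0$.

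\subsection{The Condition Is Sufficient}

Assume (\ref{cond}). We first find a formula that is allowed to depend on labels, and then remove the labels.\\

Take a finite family of labelled marked manifolds, including the empty manifold, and apply CLAIM 1. Let $W\subset{\rm Sing}\,T_{m-n}$ be generated by the singular simplices $a_M|v^*$. Let $\chi$ be the pullback of $\alpha$ along $\pi^{st}_mW\to\Omega_n^B$. By naturality of the filtration, CLAIM 2 applies to $\chi$. Hence for all $M$ in the family
$$\alpha(M)=\sum_{S\subset\{0,\dots,m+1\},\ |S|\le k}\psi_S\big((P_v(M))_{v\in S}\big)$$
for some functions $\psi_S$. Expand each $\psi_S$ in finite differences about the value $\emptyset$ of each variable, and collect terms. We may then assume that $\psi_S$ vanishes as soon as one of its arguments is $\emptyset$. The constant term is $\alpha(\emptyset)=0$. This is formula (\ref{formula}), of radius 2, for a function $\widetilde\phi$ of labelled patterns.\\

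The space of all $\R/\Z$-valued functions of labelled patterns is compact. Each labelled manifold imposes a closed condition on $\widetilde\phi$, and we have shown that any finite number of these conditions can be met. So a single $\widetilde\phi$ works for all labelled marked manifolds.\\

Fix a non-principal ultrafilter on the non-negative integers. For a pattern $P$ with $j$ vertices in all, let $P(i_1,\dots,i_j)$ be its labelling by $i_1<\dots<i_j$. Define
$$\phi(P)=\lim_{i_1}\cdots\lim_{i_j}\ \widetilde\phi\big(P(i_1,\dots,i_j)\big),$$
with all limits taken along the ultrafilter. Now let $M$ be a marked manifold with $N$ vertices. The labelled formula computes $\alpha(M)$ for every labelling $i_1<\dots<i_N$. Apply $\lim_{i_1}\cdots\lim_{i_N}$ to it. In each term the limits over the labels that do not occur have no effect, so that term tends to $\phi$ of its pattern. This proves (\ref{formula}).\\

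It remains to bound the arity. At the prime $\ell$ the first homotopy group of $\Sb$ is in degree $2\ell-3$, and $MB$ is connective. So $F^s_\ell\Omega_n^B\neq0$ forces $s(2\ell-3)\le n$. Since $\ell\le2^{2\ell-3}$, this gives $\ell^s\le2^n$. The theorem is now reduced to the four claims.

\section{Local Forms of the Pontrjagin-Thom Construction}

We use the relative existence and uniqueness theorems for normal block bundles and the relative PL transversality theorem [22]. Stable block bundles are identified with stable PL bundles. Both constructions below proceed cell by cell, solving an extension problem on each cell. The one extra rule is that {\em whenever the same extension problem occurs twice, we use the same solution.}

\subsection{From Manifolds to Maps}

We prove CLAIM 1. Take $m$ larger than all the labels, with $m-n$ large. The labelling makes each $M$ a subcomplex of $\partial\Delta^{m+1}=S^m$. Let $\sigma^*\subset S^m$ be the cell dual to a proper face $\sigma$ of $\Delta^{m+1}$. These cells form a complex $L$ isomorphic to the boundary of an $(m+1)$-simplex, whose top simplices are the $v^*$. We have $M\cap\sigma^*=D(\sigma)$ if $\sigma$ is a simplex of $M$, and $M\cap\sigma^*=\emptyset$ otherwise. In the first case $D(\sigma)$ is a proper submanifold of $\sigma^*$ of codimension $m-n$. We take as base point a vertex of $L$ in $(m+1)^*$.\\

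Define the {\em type} of a simplex $\sigma$ of $M$ to be $\sigma$ together with the labelled marked union of the stars of the vertices in the star of $\sigma$. The type of $\sigma$ determines the embedded cell $D(\sigma)$, a neighborhood of it in $M$, and the Gauss map and its lift on that neighborhood. It also determines the type of every simplex containing $\sigma$. The type of a vertex $v$ is $P_v(M)$.\\

Proceed by increasing dimension of $\sigma^*$. If $\sigma$ is not in $M$, send $\sigma^*$ to the base point. Otherwise, extend the normal block bundle already chosen for $\partial D(\sigma)\subset\partial\sigma^*$ to one for $D(\sigma)\subset\sigma^*$. Extend its classifying map. Extend the homotopy from this map to $\nu_M$ that expresses the uniqueness of the stable normal bundle. Lift the homotopy to $B$, starting from the marking. The resulting $B$-structure on the normal bundle gives a collapse map $\sigma^*\to T_{m-n}$ extending the one on $\partial\sigma^*$.\\

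By induction these problems depend only on the type of $\sigma$, hence so do our solutions. The collapse maps assemble to a Pontrjagin-Thom map $a_M$ for $M$, and $a_M|v^*$ depends only on $P_v(M)$.

\subsection{From Maps to Manifolds}

We prove CLAIM 4. Choose a triangulation $L$ of $S^m$ of mesh less than $\epsilon/(r+5)$, and a total order on its simplices.\\

Deform each $a_i$, simplex by simplex, to be transverse to the zero section. The inverse image in a simplex $\sigma$ is a compact PL manifold whose boundary is the inverse image in $\partial\sigma$. Extend the triangulation of that boundary over it, keeping the boundary a full subcomplex. Give the new vertices the names $(\sigma,1),(\sigma,2),\dots$. By our rule, all of this depends only on $a_i|\sigma$. The union of the pieces is a closed combinatorial manifold $M_i$, see [7, Ch.~II], with a normal $B$-structure representing $[a_i]$. Order its vertices lexicographically by their names.\\

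Next proceed over the simplices of $M_i$. Choose the homotopy from the classifying map of the normal bundle to $\nu_{M_i}$, as in \S4.1, and lift it to $B$. Deform the resulting lift of $\nu_{M_i}$ to a simplicial lift, which is possible for a Kan fibration. This marks $M_i$. By our rule, the marking of a simplex depends only on the data over the stars of its vertices.\\

Each simplex of $M_i$ lies in a simplex of $L$. So for a name $v=(\sigma,j)$, the restriction of $a_i$ to the $\epsilon$-ball about the barycenter of $\sigma$ determines whether $v$ is a vertex of $M_i$. If it is, the same restriction determines its marked $r$-star, with the names of all its vertices.\\

Fix a nonempty set $S$ of at most $k$ names. Group the indices $i$ according to the restriction of $a_i$ to the union of the corresponding balls. In each group the $c_i$ add up to zero. Within a group, either $S$ is a set of vertices of every $M_i$, always with the same pattern, or it is a set of vertices of none. Summing over $S$ proves the claim.

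\section{The Magnus Expansion and the Existence of Formulas}

In this section we prove CLAIM 2. Put $\pi=\pi^{st}_mW$.

\subsection{Splitting a Character}

The kernel $F^1$ of the Hurewicz map $\pi\to H_m(W)$ is finite. For a prime $\ell\le k$, let $s=s(\ell)$ be the largest integer with $\ell^s\le k$. By CLAIM 9 in the first appendix,
$$F^1_\ell\cap A_\ell^{s+1}\subset F_\ell^{s+1},$$
and $\chi$ vanishes on this group. So $\chi|F^1_\ell$ extends to a character $\chi_\ell$ of $\pi/A^{s+1}_\ell$. That quotient is killed by $\ell^{s+1}$, so $\chi_\ell$ vanishes on the other primary parts of $F^1$.\\

For primes $\ell>k$ the hypothesis says that $\chi(F^1_\ell)=0$. Thus $\chi_0=\chi-\sum_{\ell\le k}\chi_\ell$ vanishes on $F^1$, and comes from a character of $H_m(W)$. Represent that character by a cocycle $w$. Then $\chi_0[a]=\int_La^*w$, which is 1-local. It remains to prove the following.

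\claim{CLAIM 5} {\em If a homomorphism $\beta\colon\pi\to\Z/\ell^{s+1}$ vanishes on $A^{s+1}_\ell$, then $a\mapsto\beta[a]$ is $\ell^s$-local.}

\subsection{Subgroups of a Free Group}

Let $G=(GW)_m$, a free group. Let $I\subset\F_\ell[G]$ be the augmentation ideal and set $D_i=G\cap(1+I^i)$. By the theorems of Jennings and Quillen [19], $D_i$ is the mod $\ell$ restricted lower central series, and $\bigoplus I^i/I^{i+1}$ is the restricted enveloping algebra $u(\mathfrak g)$ of $\mathfrak g=\bigoplus D_i/D_{i+1}$.\\

Let $H\subset G$ be the subgroup of elements all of whose faces are trivial. There is a homomorphism $H\to\pi_mGW\to\pi$. We use the theorem of Bousfield, Curtis, Kan, Quillen, Rector and Schlesinger [2]. It says that stably the $i^{th}$ quotient of the restricted lower central series is contractible unless $i$ is a power of $\ell$, and that the terms of index $\ell^j$ give the mod $\ell$ Adams filtration. In particular,
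\begin{equation}\label{six}
H\cap D_i\ \text{ maps into }\ A^j_\ell\quad\text{whenever } i>\ell^{j-1}.
\end{equation}

Let $J_i\subset\F_\ell[H]$ be spanned by the products $(h_1-1)\cdots(h_r-1)$ with $h_b\in H\cap D_{i_b}$ and $\sum i_b\ge i$. We claim that
\begin{equation}\label{strict}
\F_\ell[H]\cap I^i=J_i.
\end{equation}
Let $\mathfrak h=\bigoplus (H\cap D_i)/(H\cap D_{i+1})$, a restricted Lie subalgebra of $\mathfrak g$. The assignment $h\mapsto h-1$ induces maps
$$u(\mathfrak h)\to\bigoplus J_i/J_{i+1}\to\bigoplus I^i/I^{i+1}=u(\mathfrak g).$$
The first is onto by the definition of $J_i$. The composite is injective by the Poincar\'e-Birkhoff-Witt theorem. So the second map is injective, and (\ref{strict}) follows by induction on $i$.

\subsection{Binomial Coefficients of an Invariant}

Since $\ell^{s+1-j}A^j_\ell\subset A^{s+1}_\ell$, the values of $\beta$ on $A^j_\ell$ are divisible by $\ell^j$. Define a ring homomorphism
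$$\theta\colon\F_\ell[H]\to\F_\ell[t]/(t^{\ell^{s+1}}),\qquad \theta(h)=(1+t)^{\beta(h)}.$$
Let $h\in H\cap D_i$, and let $j$ be least with $\ell^j\ge i$. By (\ref{six}), $\beta(h)$ is divisible by $\ell^j$. So $\theta(h)-1$ is divisible by $t^{\ell^j}$, and hence by $t^i$. It follows that $\theta(J_i)\subset(t^i)$.\\

By (\ref{strict}), for $1\le i\le\ell^s$ the coefficient of $t^i$ in $\theta$ therefore extends to a linear map
$$\lambda_i\colon\F_\ell[G]/I^{i+1}\to\F_\ell.$$

Choose an element of $(GL)_m$ with trivial faces that represents the fundamental class of the sphere $L$. It is a word $\sigma_1^{\delta_1}\cdots\sigma_R^{\delta_R}$ in $m$-simplices of $L$, possibly degenerate, with $\delta_b=\pm1$. For a pointed simplicial map $a\colon L\to W$, the word
$$h(a)=a(\sigma_1)^{\delta_1}\cdots a(\sigma_R)^{\delta_R}$$
lies in $H$ and represents $[a]$. Put $u_b=a(\sigma_b)^{\delta_b}-1\in I$. Expanding the product $h(a)=\prod(1+u_b)$ modulo $I^{i+1}$ gives
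\begin{equation}\label{binom}
\binom{\beta[a]}{i}\ \equiv\ \sum_{j\le i}\ \sum_{b_1<\dots<b_j}\lambda_i(u_{b_1}\cdots u_{b_j})\pmod\ell.
\end{equation}
Each $u_b$ depends only on the restriction of $a$ to one top simplex. Lift each summand of (\ref{binom}) separately to $\{0,\dots,\ell-1\}$. We obtain an integer valued $i$-local function $e_i(a)$ congruent to $\binom{\beta[a]}{i}$ mod $\ell$.

\subsection{Recovering the Invariant}

For $f=1+e_1t+e_2t^2+\cdots\in\Z[[t]]$, define the Newton polynomials $N_d$ by
$$t\frac{d}{dt}\log f=\sum_{d\ge1}(-1)^{d-1}N_d(e_1,\dots,e_d)\,t^d.$$
Then $N_d$ has integer coefficients, and is homogeneous of weight $d$ when $e_i$ has weight $i$. For $f=(1+t)^b$ its value is $b$.\\

Take $d=\ell^s$. If two such series agree modulo $(\ell,t^{d+1})$, their ratio is $1+\ell g$ modulo $t^{d+1}$, with $g\in t\Z[[t]]$. The coefficients of $\log(1+\ell g)$ lie in $\ell\Z_{(\ell)}$. So the two values of $N_d$ agree modulo $\ell d$. Apply this to $1+\sum e_i(a)t^i$ and $(1+t)^b$, where $b$ is an integer representing $\beta[a]$. We get
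$$\beta[a]\ \equiv\ N_{\ell^s}\big(e_1(a),\dots,e_{\ell^s}(a)\big)\pmod{\ell^{s+1}}.$$
The product of an $i$-local and a $j$-local integer valued function is $(i+j)$-local. So the right side is $\ell^s$-local. This proves CLAIM 5, and with it CLAIM 2.

\section{Commutators and the Lower Bound}

In this section we prove CLAIM 3.

\subsection{Podkorytov's Theorem}

Let $W$ be a $(q-1)$-connected finite pointed simplicial set and let $m<2q-1$, so that $\pi_mW=\pi_mGW$. The {\em Curtis filtration} $C_i\subset\pi_mW$ is the image of $\pi_m(\gamma_iGW)$. We need the main theorem of [18] only for homomorphisms, where it reads as follows.

\begin{quote}
A homomorphism from $\pi_mW$ to an abelian group vanishes on $C_{k+1}$ if and only if it vanishes on $\sum c_i[a_i]$ for every integer combination of continuous maps $a_i\colon S^m\to|W|$ that cancels on every set of at most $k$ points.
\end{quote}

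\noindent These classes $\sum c_i[a_i]$ form a subgroup. Applying the theorem to the quotient by that subgroup shows that every element of $C_{k+1}$ is such a class.

\subsection{Homologically Null Maps and the Lower Central Series}

Let $x\in F^s_\ell\Omega_n^B$. There are finite connective spectra $E_0\to MB$ and $Z\to\Sb$ such that $x$ comes from $\pi_n(Z^{\wedge s}\wedge E_0)$. Put $E_j=Z^{\wedge j}\wedge E_0$. The map $Z\to S$ induces homologically null maps $f_j\colon E_j\to E_{j-1}$. For large $q$, represent $\Sigma^qE_0,\dots,\Sigma^qE_s$ by $(q-1)$-connected finite pointed simplicial sets $W_j$ of dimension less than $2q-2$. Represent $E_0\to MB$ by a map $|W_0|\to T_q$, and put $m=n+q$.\\

Represent $f_j$ by a simplicial map $W_j\to GW_{j-1}$. Its composite into the abelianization $\widetilde\Z W_{j-1}$ is null-homotopic, so we may take it to land in $\gamma_2GW_{j-1}$.\\

For $2\le i<\ell$, the quotient $\gamma_i/\gamma_{i+1}$ is the $i^{th}$ Lie power of $\widetilde\Z W_{j-1}$. After localizing at $\ell$ it is a natural summand of the $i^{th}$ tensor power, which is $(2q-1)$-connected. Hence the group $[W_j,\gamma_2/\gamma_\ell]$ is finite of order prime to $\ell$. So a multiple $u_jf_j$, with $u_j$ prime to $\ell$, is represented by a map $W_j\to\gamma_\ell GW_{j-1}$.\\

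Extend this map to a homomorphism $GW_j\to\gamma_\ell GW_{j-1}$. It carries $\gamma_i$ into $\gamma_{\ell i}$. The composite of these $s$ homomorphisms carries $GW_s$ into $\gamma_{\ell^s}GW_0$. Thus $u_1\cdots u_s\,x$ comes from $C_{\ell^s}\subset C_{k+1}\subset\pi_mW_0$. Since $x$ is $\ell$-primary, $x$ itself comes from $C_{k+1}$.\\

Replace $|W_0|$ by a homotopy equivalent finite simplicial complex $K$. By \S6.1 there are maps $a_1,\dots,a_N\colon S^m\to K$ and integers $c_i$ such that $\sum c_i[a_i]$ maps to $x$ and $\sum c_ia_i$ cancels on every set of at most $k$ points.

\subsection{From Points to Balls}

Triangulate $K^N$ so that all the diagonals $\{y_i=y_j\}$ are subcomplexes. For small $\delta>0$, let $\rho\colon K^N\to K^N$ replace each barycentric coordinate $t$ by $\max(t-\delta,0)$ and then renormalize. This map is homotopic to the identity. It carries a neighborhood of each point into the smallest closed simplex containing that point.\\

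Put $(a_1',\dots,a_N')=\rho\circ(a_1,\dots,a_N)$. Then $a_i'$ is homotopic to $a_i$. If $a_i(z)=a_j(z)$, then $a_i'=a_j'$ near $z$.\\

Given $z_1,\dots,z_k$, group the indices $i$ by the values of $a_i$ at these points. In each group the $c_i$ add up to zero, and the $a_i'$ agree near all $k$ points. So $\sum c_ia_i'$ cancels on a neighborhood of $\{z_1,\dots,z_k\}$. By compactness of $(S^m)^k$, there is an $\epsilon>0$ such that it cancels on every union of $k$ balls of radius $\epsilon$. Composing with $K\to T_q$ proves CLAIM 3. This completes the proof of the theorem.

\section{Applications to Spin Bordism}

\subsection{The Number of Points Needed in Dimension $n$}

\claim{CLAIM 6} {\em Every character of the $n$-dimensional smooth or PL Spin bordism of a space has arity at most $2^{\varphi(n)}$. If $n\equiv3$ mod $4$, some character of $\Omega_n^{spin}(B\Z/2)$ has exactly this arity.}\\

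Localize at $\ell$. Let $R=ko$ if $\ell=2$ and $R=BP$ if $\ell$ is odd. The unit $S\to MSpin$ factors through $R$. For $\ell=2$ this is part of the splitting of [1]. As $MB$ is an $MSpin$-module, $MB\to R\wedge MB$ is split injective.\\

Apply \S1.4(iii) to the tower of connective covers of $R$, smashed with $MB$. It shows that $F^s_\ell\Omega_n^B=0$ once $s$ is at least the number of nonzero groups $\pi_iR$ with $0\le i\le n$. So
\begin{equation}\label{range}
F^s_2\Omega_n^B\ne0\ \Rightarrow\ s\le\varphi(n),\qquad
F^s_\ell\Omega_n^B\ne0\ \Rightarrow\ s\le \frac{n}{2\ell-2}\quad(\ell\text{ odd}).
\end{equation}
In the second case $\ell^s\le2^{s(\ell-1)}\le2^{\lfloor n/2\rfloor}\le2^{\varphi(n)}$. This proves the bound.\\

Multiplication by $\ell$ on the suspension spectrum of $B\Z/\ell$ is homologically null. Therefore
\begin{equation}\label{mult}
\ell^s\,\widetilde\Omega_n^{spin}(B\Z/\ell)\subset F^s_\ell,
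\end{equation}
and likewise for PL Spin bordism. For $n\equiv3$ mod 4, the group $\widetilde\Omega_n^{spin}(B\Z/2)$ maps onto $\widetilde{ko}_n(B\Z/2)$, which is cyclic of order $2^{\varphi(n)+1}$, see [6]. A faithful character of this quotient is nonzero on $F_2^{\varphi(n)}$ by (\ref{mult}). This proves the claim.\\

For example, the $\Z/8$ invariant in dimension 3 studied in [4] has arity 4, and the $\Z/16$ invariant in dimension 7 has arity 8.\\

Now fix $n$, a finite group $\Gamma$, and a bound on the degrees of vertices. Then only finitely many patterns occur in our formulas for the PL Spin bordism of $B\Gamma$, so $\phi$ is a finite table. The bordism class of a manifold with $N$ vertices is found by $O(N^k)$ consultations of such tables, with $k=2^{\varphi(n)}$.

\subsection{The Three Layers in Dimension 4}

Let $X$ be connected, and extend characters of $\widetilde\Omega_4^{spin}(X)$ by zero on $\Omega_4^{spin}(pt)=\Z$.

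\claim{CLAIM 7} {\em A character represented by a triple $(w,0,0)$ has arity $1$. Any other character represented by a triple $(w,p,0)$ has arity $2$. All remaining characters have arity $4$.}\\

The torsion group $F^1$ lies in the reduced bordism. Since $H_4(MSpin\wedge X)=H_4(X)$, it is the image of the reduced bordism of the 3-skeleton, which is a 2-group. Apply \S1.4(iii) to the connective covers of $MSpin$, smashed with $X$. It shows that $F^3=0$, and that $F^2$ lies in the image of $\widetilde\Omega_4^{spin}(X^{(2)})$.\\

Conversely, by the Atiyah-Hirzebruch spectral sequence every element of $\widetilde\Omega_4^{spin}(X^{(2)})$ is the product of the non-bounding circle with an element of $\widetilde\Omega_3^{spin}(X^{(2)})$. The latter element lies in $F^1$, because $H_3(MSpin\wedge X^{(2)})=0$. Multiplication by the circle is homologically null. So $F^2$ equals the image of $\widetilde\Omega_4^{spin}(X^{(2)})$. The claim now follows from the theorem and \S2.2.\\

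Thus the whole evaluation pairing of [5], including its Arf invariant, is a sum over sets of at most four vertices of the given triangulation. Three vertices are not enough.

\subsection{Lens Spaces}

Let $n=4t+1$ with $t\ge1$, and let $\Lambda=S^n/(\Z/3)$ be a lens space, with its Spin structure and its map to $B\Z/3$. Sullivan's orientation [17, Ch.~5] maps PL Spin bordism to 3-local $ko$-homology. The group $\widetilde{ko}_n(B\Z/3)$ is cyclic of order $3^{t+1}$, see [6]. The image of $[\Lambda]$ generates it, being nonzero in $H_n(B\Z/3)$. So in either the smooth or the PL theory there is a character $\alpha_t$ of order $3^{t+1}$ with
$$3^t\alpha_t(\Lambda)\neq0.$$
By (\ref{range}) and (\ref{mult}) its arity is exactly $3^t$. For $t=1$ this is the $\Z/9$ invariant of \S1.1.

\subsection{Sums over Auxiliary Gauge Fields}

One might hope to lower the arity by summing over auxiliary fields, in the way that an Arf invariant is a Gauss sum of a quadratic function. For $\alpha_t$ this is impossible.\\

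Let $B$ be the structure of \S7.3. Let $Y\to B$ be a fibration whose fiber has finitely many nonzero homotopy groups, all finite. Let $\omega$ be a character of $\Omega_n^Y$. A {\em gauge sum with action $\omega$} is a function
$$Z(M)=\sum_{y}\mu(y)\,e^{2\pi i\,\omega(M,y)}.$$
Here $y$ runs over the components of the space of lifts of $M\to B$ to $Y$, and the weight $\mu(y)$ depends only on the homotopy type of the component.

\claim{CLAIM 8} {\em If $\omega$ vanishes on $F^t_3\Omega_n^Y$, in particular if $\omega$ has arity less than $3^t$, then there is a manifold $M$ with $Z(M)=Z(\Lambda)$ and $\alpha_t(M)\ne\alpha_t(\Lambda)$.}\\

Let $\nu$ be the stable normal bundle of $\Lambda$, and let $\iota\in\pi_n(\Lambda^\nu)$ be the bordism class of the identity map. The stable cohomotopy ring $\pi^0(\Lambda_+)$ acts on this group. Let $\tau\in\pi^0(\Lambda_+)$ be the class of the cover $S^n\to\Lambda$, and put $\xi=\tau-3$. The class $\xi$ is pulled back from the reduced cohomotopy of an even skeleton of $B\Z/3$, so it is 3-primary. It has degree zero, so it lifts to $\Sb$. Hence $\xi^t\iota\in F^t_3$.\\

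The class $(1+\xi^t)\iota$ is a degree one normal map. Since $L_n(\Z[\Z/3])=0$ for odd $n$, see [23, \S14E], it is represented by a homotopy equivalence $M\to\Lambda$ covered by a map of normal bundles. Give $M$ the induced $B$-structure. The spaces of lifts to $Y$ for $M$ and $\Lambda$ are then equivalent. Corresponding lifts have classes in $\Omega_n^Y$ that differ by an image of $\xi^t\iota$, on which $\omega$ vanishes. So $Z(M)=Z(\Lambda)$.\\

On the other hand $\tau^2=3\tau$, so $\xi^t=(-3)^{t-1}\xi$. The image of $\xi\iota$ in $\Omega_n^B$ is $[S^n]-3[\Lambda]=-3[\Lambda]$. Therefore $[M]-[\Lambda]=(-3)^t[\Lambda]$, on which $\alpha_t$ is nonzero. This proves the claim.\\

At the prime 3, an action built from the three layers of supercohomology factors through homology, and so vanishes on $F^1_3$. Hence no gauge sum with such an action has the $\Z/9$ invariant as its phase, even if its cochains are allowed to depend on the tangent bundle.

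\section{Appendices}

\subsection{Comparison of the Two Adams Filtrations}

\claim{CLAIM 9} {\em If $W$ is a finite pointed complex of dimension at most $m$, then $F^1_\ell\cap A^s_\ell\subset F^s_\ell$ in $\pi_m^{st}W$ for all $s\ge1$.}\\

Localize at $\ell$. By Cartan's computation, the integral homology of $H\Z$ is killed by $\ell$ in positive degrees. So $K_j=H\Z\wedge\Sb^{\wedge j}$ is an $H\F_\ell$-module for $j\ge1$. The fiber of $\Sb^{\wedge j}\to K_j$ is $\Sb^{\wedge(j+1)}$.\\

We construct a tower $S=X_0\leftarrow X_1\leftarrow\cdots$ whose cofibers are $H\F_\ell$-modules, together with fiber sequences
$$\Sb^{\wedge j}\to X_j\to H\Z\qquad(j\ge1)$$
whose connecting maps are divisible by $\ell$. The tower will restrict to the standard tower on the fibers, and will cover multiplication by $\ell$ on $H\Z$ at each step.\\

Let $X_1$ be the pullback of $S\to H\Z$ along $\ell\colon H\Z\to H\Z$. Suppose $X_j$ is given. Its connecting map is divisible by $\ell$ and $K_j$ is an $H\F_\ell$-module, so $\Sb^{\wedge j}\to K_j$ extends over $X_j$. The fiber of the extension maps to $H\Z$ with fiber $\Sb^{\wedge(j+1)}$. Let $X_{j+1}$ be its pullback along $\ell$. Then $X_{j+1}$ is the fiber of a map $X_j\to K_j\times H\F_\ell$, and it has the required properties.\\

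Let $x\in F^1_\ell\cap A^s_\ell$. By \S1.4(iii), $x$ lifts to $\widetilde x\in\pi_m(X_s\wedge W)$. Let $z\in H_m(W)$ be the image of $\widetilde x$. Then $\ell^sz$ is the Hurewicz image of $x$, which is zero. Since $\dim W\le m$, the group $H_m(W)$ is torsion free, so $z=0$. Hence $\widetilde x$ lifts to $\Sb^{\wedge s}\wedge W$, and $x\in F^s_\ell$.

\subsection{Framed Manifolds}

Take $B$ contractible, so that $\Omega_n^B$ is the $n^{th}$ stable stem. By CLAIM 9 with $W=S^0$, the filtration $F^s_\ell$ is then the classical mod $\ell$ Adams filtration of the $\ell$-primary part. The theorem describes that filtration in purely combinatorial terms.\\

The mod 2 Hopf invariant in dimensions 1, 3 and 7 has arity 2. By Browder's theorem [3], the Kervaire invariant is detected exactly in filtration 2. So it has arity 4 in every dimension in which it is nonzero. A faithful character of the third stem $\Z/24$ has arity 8, since the element of order 2 has filtration 3 and the elements of order 3 have filtration 1.

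\section*{References}

\noindent 1. D. W. Anderson, E. H. Brown and F. P. Peterson, The structure of the Spin cobordism ring, Ann. of Math. 86 (1967).\\

\noindent 2. A. K. Bousfield, E. B. Curtis, D. M. Kan, D. G. Quillen, D. L. Rector and J. W. Schlesinger, The mod-$p$ lower central series and the Adams spectral sequence, Topology 5 (1966).\\

\noindent 3. W. Browder, The Kervaire invariant of framed manifolds and its generalization, Ann. of Math. 90 (1969).\\

\noindent 4. G. Brumfiel and J. Morgan, The Pontrjagin Dual of 3-Dimensional Spin Bordism, arXiv:1612.02860.\\

\noindent 5. G. Brumfiel and J. Morgan, The Pontrjagin Dual of 4-Dimensional Spin Bordism, arXiv preprint, March 2018.\\

\noindent 6. R. R. Bruner and J. P. C. Greenlees, Connective Real K-Theory of Finite Groups, Math. Surveys and Monographs 169, 2010.\\

\noindent 7. S. Buoncristiano, C. P. Rourke and B. J. Sanderson, A Geometric Approach to Homology Theory, London Math. Soc. Lecture Notes 18, 1976.\\

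\noindent 8. A. Debray, M. Yu and W. Ye, Symmetric Gapped States and Symmetry-Enforced Gaplessness in 3 Dimensions, arXiv:2602.12335.\\

\noindent 9. M. Del Zotto, A. Gadde and P. Putrov, Multipartite Entanglement, TQFT Partition Functions and PL Bordism, arXiv:2611.07000.\\

\noindent 10. A. A. Gaifullin, Local formulae for combinatorial Pontryagin classes, Izv. Math. 68 (2004).\\

\noindent 11. D. Gaiotto and A. Kapustin, Spin TQFTs and fermionic phases of matter, arXiv:1505.05856.\\

\noindent 12. M. Goussarov, M. Polyak and O. Viro, Finite-type invariants of classical and virtual knots, Topology 39 (2000).\\

\noindent 13. Z-C. Gu and X-G. Wen, Symmetry-protected topological orders for interacting fermions, Phys. Rev. B 90, 115141 (2014).\\

\noindent 14. A. Kapustin, R. Thorngren, A. Turzillo and Z. Wang, Fermionic Symmetry Protected Topological Phases and Cobordisms, arXiv:1406.7329.\\

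\noindent 15. N. J. Kuhn, Adams filtration and generalized Hurewicz maps for infinite loopspaces, Invent. Math. 214 (2018).\\

\noindent 16. N. Levitt and C. Rourke, The existence of combinatorial formulae for characteristic classes, Trans. Amer. Math. Soc. 239 (1978).\\

\noindent 17. I. Madsen and R. J. Milgram, The Classifying Spaces for Surgery and Cobordism of Manifolds, Ann. of Math. Studies 92, 1979.\\

\noindent 18. S. S. Podkorytov, The order of a homotopy invariant in the stable case, Sb. Math. 202 (2011).\\

\noindent 19. D. G. Quillen, On the associated graded ring of a group ring, J. Algebra 10 (1968).\\

\noindent 20. A. A. Ranicki, Algebraic L-Theory and Topological Manifolds, Cambridge Tracts in Math. 102, 1992.\\

\noindent 21. D. C. Ravenel, Complex Cobordism and Stable Homotopy Groups of Spheres, Academic Press, 1986.\\

\noindent 22. C. P. Rourke and B. J. Sanderson, Block bundles I, II, III, Ann. of Math. 87 (1968).\\

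\noindent 23. C. T. C. Wall, Surgery on Compact Manifolds, second edition, Math. Surveys and Monographs 69, 1999.\\

\noindent 24. Q-R. Wang and Z-C. Gu, Construction and classification of symmetry protected topological phases in interacting fermion systems, arXiv:1811.00536.

\end{document}
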